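# String-Net Models with Irrational Statistics: Gapped Phases beyond Commuting Projectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a class of $3d$ quantum spin systems from an integer Laurent polynomial $K$ with no zeros on the unit circle. The sites are finite-dimensional, the interaction is translation invariant and of finite range, and the spectral gap is stable. The excitations move in planes and braid through the Fourier coefficients of $1/K$, which can be irrational. These phases contain no commuting projector Hamiltonian, and no frustration-free Hamiltonian that is reflection positive across the planes. This remains true after stacking with any other system.

**Contents.** 1. Introduction. 2. Trailer: A Golden Toric Code. 3. Layered String-net Model. 4. Solving Local Ground States. 5. Stable Phases without Commuting Projectors. 6. Examples.

## 1 Introduction

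The standard solvable models of topological order are sums of commuting local projections. This is the case for quantum doubles [Kit03] and string-nets [LW05] in two dimensions, and for fracton codes [Haa11, VHF16] in three. String-nets are expected to exhaust the planar phases with a gappable boundary, and this has been proved under the entanglement bootstrap axioms [KR24]. The familiar obstructions to a commuting projector model are thermal and electric Hall conductances [Kit06, KF20]. They cancel when a system is stacked with its time reverse.

Liu and Zhao [LZ25] proposed to replace commutativity by frustration-freeness and reflection positivity, which still produce a boundary algebra. In [LZ26] they built non-commuting string-net models of this kind. They asked whether these models are stable, and whether commuting projectors could give the same ground states. Two general questions lie behind this. Is there a stable phase that commuting projectors miss for a reason that no stacking can cancel? If so, does the reflection positive, frustration-free class reach it?

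Field theory suggests candidates in three dimensions. Stacks of coupled quantum Hall layers were predicted to have irrational charge and statistics [QJM89, NPS00]. Ma, Shirley, Cheng, Levin, McGreevy and Chen [MSC+22] studied these infinite-component Chern–Simons theories as fracton orders, and gave a physical argument for a lattice realization with $U(1)$ gauge fields. We know of no earlier proof that such a phase occurs for finite spins, or that it has no commuting projector model.

In this paper we prove both statements for the doubled theories, and answer the two questions. The input is a nonconstant Laurent polynomial $K(z)=K(z^{-1})$ with integer coefficients and no zeros on the unit circle. Let $\Gamma$ be its convolution inverse on $\mathbb Z/L$.

**Theorem 1** (Theorem 5.3). *There is a real, translation invariant, finite-range interaction on $\mathbb Z^3$, with finite-dimensional sites, which has the following properties on every large torus $(\mathbb Z/L)^3$.*

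1. *The lowest $\prod_{\zeta^L=1}K(\zeta)^2$ eigenvalues agree up to $O(L^{-\infty})$, and a uniform gap separates them from the rest. The corresponding states are locally indistinguishable.*
2. *Each layer $j$ carries two crossing string operators $\bar X_j,\bar Z_j$. They act unitarily on these states, with $\bar Z_j\bar X_k=e^{2\pi\mathrm i\Gamma_{j-k}}\bar X_k\bar Z_j$.*
3. *Both properties survive every sufficiently weak local perturbation.*

For $K=3-z-z^{-1}$, the braiding phase within a layer converges exponentially fast to $e^{2\pi\mathrm i/\sqrt5}$. In a planar theory with finitely many anyon types, such a phase must be a root of unity [Vaf88].

**Theorem 2** (Theorem 5.6). *This phase contains no finite-range commuting projector Hamiltonian. It contains no frustration-free Hamiltonian that is reflection positive across all planes between layers. Both statements remain true after stacking with an arbitrary system.*

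The construction spreads the edge qudit of a string-net model along a line of finite spins. It uses the digit expansions and homoclinic points of algebraic dynamics [ES97, LS99], smoothed by a projection of Rieffel type [Rie81]. This gives an exactly solvable frustration-free model with exponential tails. We prove that it is stable and then cut off the tails. The stability proof follows the scheme of [BH11, MZ13], whose theorems assume a finite-range starting point. Theorem 2 uses the compression of logical operators familiar from [BPT10, HP12], together with the winding number of Exel and Loring [EL89].

Several questions remain. Our finite-range model is not claimed to be frustration-free, and we do not know whether the phase contains one that is. Both versions of the model are reflection positive in the two directions within the layers, so one can ask for their boundary algebras. We do not treat the undoubled theories of [MSC+22], or the planar models of [LZ26].

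The paper is organized as follows. Section 2 describes the simplest case, and Section 3 defines the model. Section 4 finds its ground states and proves local indistinguishability. Section 5 proves the two theorems, and Section 6 gives examples.

## 2 Trailer: A Golden Toric Code

Let $\phi=\frac{1+\sqrt5}2$. Take a ring of $L$ spins with basis states $n_j\in\{-4,\dots,4\}$. For a configuration $n$, let $u\in\mathbb R^L$ solve
$$3u_j-u_{j-1}-u_{j+1}=n_j .$$
Up to terms that wrap around the ring, $u_j=5^{-1/2}\sum_k\phi^{-2|j-k|}n_k$. So $u_j$ is a local observable with exponential tails.

Modulo $1$, the vectors $u$ form a group $G$ of order $\phi^{2L}+\phi^{-2L}-2$. For $\theta\in G$ put
$$|\theta\rangle=\sum_{\substack{u\equiv\theta\\ |u_j|<1}}\ \prod_j\cos\frac{\pi u_j}2\ |n\rangle .$$
These states are orthonormal, because $\cos^2+\sin^2=1$. Hence the ring stores one qudit of dimension $|G|$, which is about $\phi^2$ per site.

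The clock operator $Z_j=e^{2\pi\mathrm iu_j}$ is localized near $j$. So is a shift operator $X_j$, which raises $n_j$ by one and then restores the cosine weights. Raising $n_j$ moves $u_j$ by almost exactly $1/\sqrt5$, so $Z_jX_j\approx e^{2\pi\mathrm i/\sqrt5}X_jZ_j$.

Now stand such rings on the edges of a square lattice and impose the toric code constraints for $G$. The result is a three-dimensional system, and the phase above is the braiding phase of its excitations.

## 3 Layered String-net Model

### 3.1 Preliminaries

We work on $\Lambda=(\mathbb Z/L)^3$, with the maximum distance and with $L$ large. The $j$-th *layer* is $\{x_3=j\}$. Constants $C,c>0$ may change from line to line and never depend on $L$. The symbol $O(r^{-\infty})$ denotes a bound, uniform in $L$, that decays faster than every power of $r$. Let $\mathbb E_{x,r}$ be the normalized partial trace over the sites at distance more than $r$ from $x$.

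**Definition 3.1.** A uniformly bounded family $(W_x)_{x\in\Lambda}$ is *exponentially local* if $\|W_x-\mathbb E_{x,r}W_x\|\le Ce^{-cr}$. It is *almost local* if this norm is $O(r^{-\infty})$.

A unitary $U$, given for each $L$, is *locality preserving* if the following holds. For every $O$ supported in a set $Y$, both $UOU^*$ and $U^*OU$ are within $|Y|\,\|O\|\,O(r^{-\infty})$ of an operator supported in the $r$-neighbourhood of $Y$.

Two low-energy projections are in the *same phase* if a locality preserving unitary relates them, after adding ancillas in a product state. A uniformly gapped path of local Hamiltonians gives such a unitary [HW05, BMNS12].

Fix $K(z)=\sum_{|k|\le D}K_kz^k$ with $K_k=K_{-k}\in\mathbb Z$, $D\ge1$, $K_D\ne0$, and no zeros on $|z|=1$. Put
$$\|K\|=\sum_k|K_k|,\qquad \eta=1/\|K\|,\qquad M=\|K\|-1 .$$
The Fourier coefficients $\Gamma^\infty_k$ of $1/K$ decay exponentially. Convolution by $K$ on $\mathbb Z/L$ is therefore invertible. Its inverse is convolution by
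$$\Gamma_k=\sum_{m\in\mathbb Z}\Gamma^\infty_{k+mL},\qquad |\Gamma_k|\le Ce^{-c|k|},$$
where $|k|$ is the distance from $0$ on the ring. Define
$$G=\{\theta\in(\mathbb R/\mathbb Z)^L:K\theta=0\}=\Gamma\mathbb Z^L/\mathbb Z^L,\qquad |G|=\prod_{\zeta^L=1}|K(\zeta)| .$$
For $t\in\mathbb R/\mathbb Z$, we write $|t|$ for its distance from $0$. The unit vectors of $\mathbb Z^L$ are $\delta_j$.

**Lemma 3.2.**

1. *Let $\theta\in(\mathbb R/\mathbb Z)^L$. If $(K\theta)_k=0$ for $|k-j|\le r$ and $|\theta_k|<\eta$ for $|k-j|\le r+D$, then $|\theta_j|\le Ce^{-cr}$. If these conditions hold for all $k$, then $\theta=0$.*
2. *Every element of $G$ is $\Gamma n \bmod 1$ for some $n\in\mathbb Z^L$ with $\|n\|_\infty\le\|K\|$.*
3. *There is a $j$ with $|j-L/2|\le2D$ and $\Gamma_j\neq0$.*

*Proof.* Lift $\theta$ to $u\in[-\frac12,\frac12)^L$, and put $n=Ku$. Then $\|n\|_\infty\le\|K\|$ and $u=\Gamma n$, which proves (2). In (1), $n_k$ is an integer of modulus less than one for $|k-j|\le r$. So it vanishes there, and the claim follows from the decay of $\Gamma$.

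Suppose (3) fails. The recursion $(K\Gamma)_k=0$, valid for $0<k<L$, then gives $\Gamma_j=0$ for $0\le j\le L/2$. Since $\Gamma$ is even, this contradicts $(K\Gamma)_0=1$. ∎

### 3.2 A qudit spread along a line

Let $\mathcal V$ be the Hilbert space with orthonormal basis $|u\rangle$, $u\in\mathbb R$, and let $S(t)|u\rangle=|u+t\rangle$. The *fibre* over $\theta\in\mathbb R/\mathbb Z$ is the closed span of the $|u\rangle$ with $u\equiv\theta$. For $0\le t\le1$ define
$$e(t)=\cos\tfrac{\pi t}2\,|t\rangle+\sin\tfrac{\pi t}2\,|t-1\rangle,\qquad e^\perp(t)=\sin\tfrac{\pi t}2\,|t\rangle-\cos\tfrac{\pi t}2\,|t-1\rangle .$$
Since $e(0)=e(1)$, the function $e$ is defined on $\mathbb R/\mathbb Z$. Extend $e^\perp$ to $\mathbb R$ by $e^\perp(t)=|t\rangle$ for $t\ge1$ and $e^\perp(t)=-|t-1\rangle$ for $t\le0$.

The vectors $e(\theta)$ and $e^\perp(t)$ form an orthonormal basis of $\mathcal V$. Let $\Pi$ project onto the span of the $e(\theta)$. Define a one-parameter group of unitaries by
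$$T(t)e(\theta)=e(\theta+t),\qquad T(t)e^\perp(s)=e^\perp(s+t),$$
and put $J(t)=S(-t)T(t)$. Then $T(t)$ commutes with $\Pi$, it maps the fibre over $\theta$ to the fibre over $\theta+t$, and $T(1)\Pi=\Pi$.

The operators $\Pi$ and $T(t)$ are real. The flip $u\mapsto-u$ sends $e(\theta)$ to $e(-\theta)$ and $e^\perp(t)$ to $-e^\perp(1-t)$. So it fixes $\Pi$ and sends $T(t)$ to $T(-t)$.

Call a fibre-preserving contraction $Y$ *Lipschitz* if $\|S(-s)YS(s)-Y\|\le2\pi|s|$ for all $s$.

**Lemma 3.3.** *We have $\|T(t)-S(t)\|\le\frac\pi2|t|$ and $\|J(t)-J(t')\|\le\frac\pi2|t-t'|$. The operators $\Pi$, $J(t)$ and $e^{2\pi\mathrm iu}$ are Lipschitz.*

*Proof.* Suppose $\theta$ and $\theta+t$ lie in $[0,1]$. On the fibre over $\theta$, the operator $J(t)$ rotates the plane of $|\theta\rangle,|\theta-1\rangle$ by the angle $\pi t/2$ and fixes its complement. For general $t$, cut the interval from $\theta$ to $\theta+t$ at the integers and use the triangle inequality. This proves the first bound.

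The second bound follows from $J(t+s)=S(-t)J(s)T(t)$. Both $\Pi$ and $T(t)$ commute with $T(s)$, so the first bound shows that $\Pi$ and $J(t)$ are Lipschitz. The case of $e^{2\pi\mathrm iu}$ is immediate. ∎

A *column* is the space $\widehat{\mathcal H}=\ell^2(\mathbb Z^L)$, and we call the coordinates $n_j$ *digits*. Embed it in $\mathcal V^{\otimes L}$ by $u=\Gamma n$. Its image is the sum, over $\theta\in G$, of the tensor products of the fibres over the $\theta_j$. Hence the following operators act on it:
$$\Pi_j,\qquad Z_j=e^{2\pi\mathrm iu_j},\qquad X^m=\bigotimes_kT\big((\Gamma m)_k\big)\quad(m\in\mathbb Z^L).$$
Put $X_j=X^{\delta_j}$. The $\Pi_j$ commute with all of these operators, and
$$Z_jX^m=e^{2\pi\mathrm i(\Gamma m)_j}X^mZ_j,\qquad X^{K\delta_j}\Pi_j=\Pi_j. \tag{3.1}$$
If $S^m$ denotes the shift $n\mapsto n+m$, then
$$X^m=S^m\bigotimes_kJ\big((\Gamma m)_k\big). \tag{3.2}$$

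The common range of the $\Pi_j$ has the orthonormal basis $|\theta\rangle=\bigotimes_je(\theta_j)$, $\theta\in G$, and $X^m|\theta\rangle=|\theta+\Gamma m\rangle$. These vectors involve only $|u_j|<1$, and hence only $|n_j|\le M$. So they lie in the finite spin chain
$$\mathcal H=(\mathbb C^{2M+1})^{\otimes L}\subset\widehat{\mathcal H}$$
spanned by the digits in $[-M,M]$. We write $\underline O$ for the compression of $O$ to $\mathcal H$, and likewise for several columns.

**Lemma 3.4.** *Let $O$ be $\Pi_0$, $Z_0$ or $X_0$. For every $r$ there is an operator $O^{[r]}$ on the spins in $[-r,r]$, independent of $L$, such that $\|\underline O-O^{[r]}\|\le Ce^{-cr}$ whenever $L>4r$.*

*Proof.* We may assume $r\ge2D$. In the formula (3.2) for $X_0$, omit the factors with $|k|>r/2$, and replace $\Gamma_k$ by $\Gamma_k^\infty$ in the others. By Lemma 3.3 this costs $Ce^{-cr}$. Apart from the on-site factor $S^{\delta_0}$, each of the three operators is now a product of Lipschitz operators $Y_k$, acting on coordinates $u_k$ with $|k|\le r/2$. In terms of digits,
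$$Y_k|n\rangle=\sum_{t\in\mathbb Z}\langle u_k+t|Y_k|u_k\rangle\,|n+tK\delta_k\rangle .$$
Define $Y_k'$ by the same formula, with $u_k$ replaced by $u_k'=\sum_{|l|\le r}\Gamma^\infty_{k-l}n_l$. It involves only the digits in $[-r,r]$ and does not depend on $L$.

For $|k|,|k'|\le r/2$, the move $n\mapsto n+K\delta_{k'}$ changes both $u_k$ and $u'_k$ by $\delta_{kk'}$. Therefore $Y_k'$ is a contraction, and all the $Y_k$ and $Y_k'$ conserve the differences $u_k-u'_k$. On $\mathcal H$ these differences are at most $Ce^{-cr}$. On the invariant subspace where this bound holds, the Lipschitz property gives $\|Y_k-Y_k'\|\le Ce^{-cr}$. Replace the factors one at a time and compress to $\mathcal H$. ∎

### 3.3 Local Interaction

Take the square lattice on $(\mathbb Z/L)^2$ and cut every edge at its midpoint. The resulting cell complex has *nodes* $v$, which are the vertices and midpoints, *links* $a$, which are the half-edges, and *plaquettes* $p$. Orient the links along the coordinate axes, and let $\partial$ be the boundary map.

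Put a column on every link. The site above a vertex in layer $j$ holds the $j$-th digits of its four links, so it has dimension $(2M+1)^4$. We regard $u$ and $m$ as $1$-chains with coefficients in $\mathbb R^L$ and $\mathbb Z^L$. Define
$$A_{v,j}=e^{2\pi\mathrm i(\partial u)_{v,j}},\qquad B_{p,j}=X^{\partial p\otimes\delta_j}.$$
By (3.1) and $\partial^2=0$, all the operators $\Pi_{a,j}$, $A_{v,j}$, $B_{p,j}$ commute. Set
$$\widehat H=\sum_{a,j}(1-\Pi_{a,j})+\sum_{v,j}(2-A_{v,j}-A_{v,j}^*)+\sum_{p,j}(2-B_{p,j}-B_{p,j}^*),\qquad H=\underline{\widehat H}.$$

The operator $\widehat H$ acts on unbounded digits and is only a tool. The Hamiltonian $H$ acts on finite spins. Its terms are positive and need not commute. We attach each term to a nearby site, and Lemma 3.4 shows that they form an exponentially local family.

To obtain a finite-range model, fix $r$ and take the terms of $H$ for $L=8r$. For a term attached to layer $j$, apply the normalized partial trace over all layers at distance more than $r$ from $j$. The results define a real, translation invariant, finite-range interaction on $\mathbb Z^3$. Let $H^{(r)}$ be its Hamiltonian on $\Lambda$.

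For $L\ge8r$, Lemma 3.4 shows that a term of $H^{(r)}-H$ has norm at most $Ce^{-cr}$. It also shows that its tail beyond distance $t$ is at most $Ce^{-c\max(r,t)}$. Hence
$$H^{(r)}=H+e^{-cr}V, \tag{3.3}$$
where $V$ is the sum of an exponentially local family whose bounds do not depend on $r$.

Following [FILS78, LZ25], an interaction is *reflection positive* across a plane if it has the following form. There is a reflection $\Theta$, implemented by on-site antiunitaries, which permutes the terms. Each term that meets both sides equals
$$F+\Theta(F)-\sum_kO_k\Theta(O_k), \tag{3.4}$$
with $F=F^*$ and the $O_k$ supported on one side. The next statement is the analogue of the result of [JL20] for Levin–Wen models.

**Proposition 3.5.** *The interactions of $H$ and $H^{(r)}$ are reflection positive across the planes $x_1\in\mathbb Z+\frac12$ and $x_2\in\mathbb Z+\frac12$.*

*Proof.* Let $\Theta$ take complex conjugates and move each column to the mirror link. Let it also flip the signs of the digits on links parallel to the plane. It preserves the finite spins and sends each $\Pi$, $A$, $B$ to the operator of the mirror cell.

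For a node or plaquette bisected by the plane, $A$ or $B$ equals $O\,\Theta(O)$, where $O$ collects the factors on one side. The corresponding term is $2-O\,\Theta(O)-O^*\Theta(O^*)$. Compression and partial trace act on each column separately and commute with $\Theta$, so they preserve this form. ∎

## 4 Solving Local Ground States

### 4.1 Ground states and strings

Use the joint spectral measure of the commuting operators in $\widehat H$, and write $A_{v,j}=e^{2\pi\mathrm i\alpha_{v,j}}$ and $B_{p,j}=e^{2\pi\mathrm i\beta_{p,j}}$. We always have $K\alpha_v=0$. By (3.1), $(K\beta_p)_j=0$ whenever $\Pi_{a,j}=1$ for the links of $p$.

Call a term *violated* if $\Pi_{a,j}=0$, $|\alpha_{v,j}|\ge\eta/2$ or $|\beta_{p,j}|\ge\eta/2$, respectively. A violated term has energy at least
$$\kappa=4\sin^2(\pi\eta/2)\le1 .$$
Let $P_{x,R}$ be the spectral projection onto the event that no term within distance $R$ of $x$ is violated. Let $\widehat H_{x,R}$ be the sum of these terms. Then
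$$1-P_{x,R}\le\kappa^{-1}\widehat H_{x,R}. \tag{4.1}$$
For the terms within distance $R/2$ of $x$, Lemma 3.2(1) gives
$$\|(A_{v,j}-1)P_{x,R}\|+\|(B_{p,j}-1)P_{x,R}\|\le Ce^{-cR}. \tag{4.2}$$
Let $P=P_{x,L}$ be the projection onto the event that no term is violated.

**Proposition 4.1.** *The range of $P$ lies in the space of the finite spins and has dimension $|G|^2$. Every term of $H$ annihilates it, and $H\ge\kappa(1-P)$.*

*Proof.* If no term is violated, Lemma 3.2(1) gives $\alpha=\beta=0$. So every term of $\widehat H$ annihilates $P$, and $\widehat H\ge\kappa(1-P)$. The range of $P$ lies in the common range of all $\Pi_{a,j}$, hence in the space of the finite spins. Both statements therefore survive compression.

That common range has an orthonormal basis labelled by $G$-valued $1$-chains. The condition $A=1$ selects the cycles, and $B=1$ imposes invariance under adding boundaries. So the ground states are labelled by the first homology of the $2$-torus with coefficients in $G$, which is $G^2$. ∎

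Let $\sigma$ be a straight closed path of links in direction $1$. Let $\sigma^*$ be the set of links crossed by a straight closed dual path in direction $2$. Define
$$\bar X_j=\prod_{a\in\sigma}\underline{X_{a,j}},\qquad \bar Z_j=\prod_{a\in\sigma^*}\underline{Z_{a,j}} .$$

**Proposition 4.2.** *The contractions $\bar X_j$ and $\bar Z_j$ commute with $P$ and are unitary on its range. On that range,*
$$\bar Z_j\bar X_k=e^{2\pi\mathrm i\Gamma_{j-k}}\bar X_k\bar Z_j. \tag{4.3}$$
*Each of them is within $CLe^{-cr}$ of an operator supported within distance $r$ of its loop in layer $j$.*

*Proof.* Before compression, these are unitaries that commute with all terms of $\widehat H$. The two loops share exactly one link, so (4.3) follows from (3.1). The last claim follows from Lemma 3.4. ∎

**Remark 4.3.** The phase in (4.3) is also a braiding phase in the plane. Apply an open $X$-string in layer $k$ to a ground state. It creates two excitations with $\alpha_v=\pm\Gamma\delta_k$ at its ends, and their energy is exponentially localized near layer $k$. Open $Z$-strings create and move a second kind of excitation in the same way. A closed $Z$-string in layer $j$ around one end is the product of the enclosed $A_{v,j}$. So it acts by $e^{\pm2\pi\mathrm i\Gamma_{j-k}}$, whatever its shape.

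### 4.2 Local indistinguishability

Put $\omega(O)=\operatorname{Tr}(PO)/\operatorname{Tr}P$. Let $O$ act on the finite spins in a ball. Extend it to an operator $\widehat O$ on the unbounded digits of that ball, by letting it vanish when one of these digits is outside $[-M,M]$.

**Theorem 4.4.** *If $O$ is supported within distance $r\ge1$ of $x$, then for all $R\le L$,*
$$\|P_{x,R}\widehat OP_{x,R}-\omega(O)P_{x,R}\|\le\|O\|\,e^{Cr^3-cR}.$$

*Proof.* Replacing $R$ by $R/4$, we may assume $R\le L/4$. We may also assume that $R$ exceeds a large multiple of $r^3$, since otherwise the bound is trivial. Write $Q=P_{x,R}$, and write $\approx$ for equality up to $Ce^{-cR}$. Factors polynomial in $R$ are absorbed in this error.

The operator $\widehat O$ is a combination of $e^{Cr^3}$ matrix units, with coefficients at most $\|O\|$. Each matrix unit has the form $S^m\varphi$. Here $m$ is supported in the ball, $\|m\|_\infty\le2M$, and $\varphi$ is the indicator that the digits in the ball take prescribed values. It suffices to show that $QS^m\varphi\, Q$ is approximately a multiple of $Q$. The resulting scalar for $O$ is then close to $\omega(O)$, because $P\le Q$.

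*Step 1: removing the shift.* Put $\mu=\Gamma\partial m$. It is bounded and decays exponentially away from the ball. The operator $S^m\varphi$ shifts $\alpha$ by $\mu$.

Suppose that $\mu$ is not integer-valued. By Lemma 3.2(1), some entry $\mu_{v,j}$ is at least $\eta$ away from $\mathbb Z$. This entry lies within distance $r+C$ of $x$. The term $A_{v,j}$ is then violated either before or after the shift, so $QS^m\varphi\, Q=0$.

Suppose now that $\mu$ is integer-valued. Then it is supported within distance $r+C$ of $x$. Its sum over each layer vanishes, as does that of $\partial m$. Hence $\mu=\partial\nu$ for an integer $1$-chain $\nu$. The chain $m-K\nu$ is a cycle in a square, so
$$m=K\nu+\partial\lambda$$
for an integer $2$-chain $\lambda$. Both $\nu$ and $\lambda$ can be chosen within distance $r+C$ of $x$, with entries polynomial in $r$. By (3.1), $QX^{K\nu}=Q$. By (4.2), $QX^{\partial\lambda}\approx Q$. Therefore (3.2) gives
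$$QS^m\varphi\,Q\approx Q\Big(\bigotimes_{a,k}J\big((\Gamma m)_{a,k}\big)^*\Big)\varphi\,Q. \tag{4.4}$$

*Step 2: reduction to a function.* Let $\Sigma$ be the set of pairs $(a,k)$ such that the column $a$ meets the ball and $|k-x_3|\le R/8$. By Lemma 3.3, we may omit the factors in (4.4) that lie outside $\Sigma$.

The indicator of $n_{a,k}=t$ equals $\max(0,1-|(Ku)_{a,k}-t|)$. So $\varphi$ is a Lipschitz function of the coordinates $u$ in $\Sigma$. The operator between the two $Q$'s is now a fibre-preserving contraction $Y$ on $\mathcal V^{\otimes\Sigma}$. Define
$$F(\theta)=\Big\langle\bigotimes_\Sigma e(\theta_{a,k}),\;Y\bigotimes_\Sigma e(\theta_{a,k})\Big\rangle,\qquad\theta\in(\mathbb R/\mathbb Z)^\Sigma .$$
By Lemma 3.3, $F$ has a Lipschitz constant polynomial in $R$. The projection $\prod_\Sigma\Pi_{a,k}$ dominates $Q$ and has rank one in each fibre of $\mathcal V^{\otimes\Sigma}$. Hence $QYQ=QF(\theta)Q$, where $\theta=u\bmod1$ is regarded as a diagonal operator.

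*Step 3: averaging.* Take a square of plaquettes of side $2r+C$ whose interior contains the links of $\Sigma$. Let $g$ be a $G$-valued $2$-chain on this square. By Lemma 3.2(2), $g=\Gamma\lambda$ modulo $1$, with $\lambda$ a bounded integer chain. Let $\lambda'$ be the restriction of $\lambda$ to the layers $|k-x_3|\le R/4$.

By (4.2), $X^{\partial\lambda'}Q\approx Q$. Conjugation by $X^{\partial\lambda'}$ shifts $\theta$ by $\partial\Gamma\lambda'$, and this is approximately $\partial g$ on $\Sigma$. So $QF(\theta)Q\approx QF(\theta+\partial g)Q$, uniformly in $g$. We may therefore replace $F$ by its average $\bar F$ over all $g$.

*Step 4: the average is nearly constant.* Consider a $G$-valued chain $\theta$ that occurs in the range of $Q$. Choose a spanning tree of the dual graph of the square. Choose $g$ so that $\theta-\partial g$ vanishes on the links crossed by the tree.

On any other interior link, $\theta-\partial g$ equals, up to sign, the sum of $(\partial\theta)_v$ over the nodes enclosed by the corresponding dual cycle. We have $\partial\theta=\alpha$, which is approximately zero within distance $R/2$ of $x$ by Lemma 3.2(1). So $\theta-\partial g\approx0$ on $\Sigma$, and
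$$\bar F(\theta)=\bar F(\theta-\partial g)\approx\bar F(0).$$
Thus $QS^m\varphi\,Q\approx\bar F(0)Q$. ∎

## 5 Stable Phases without Commuting Projectors

### 5.1 Stability of the gap

**Lemma 5.1.** *Let $(W_x)$ be an almost local family of self-adjoint operators that commute with $P$. Then*
$$\pm\sum_x\big(W_x-\omega(W_x)\big)\le CH+O(L^{-\infty}).$$
*The bounds depend only on $K$ and on the locality bounds of the family.*

*Proof.* Subtracting constants, we may assume $\omega(W_x)=0$. Apply Theorem 4.4 to $\mathbb E_{x,r}W_x$ with $r=\lfloor L^{1/4}\rfloor$ and $R=L$. This gives
$$\|W_xP\|=\|PW_xP\|=O(L^{-\infty}).$$

Write $W_x=\sum_{t\ge0}(\mathbb E_{x,t}-\mathbb E_{x,t-1})W_x$, where $\mathbb E_{x,-1}=0$. Extend the $t$-th summand from the ball of radius $t$, as in Section 4.2, and let $\widehat W_x$ be the sum of the extensions. It is uniformly bounded and self-adjoint, and its compression is $W_x$.

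For large $R\le L$, put $r=\lfloor R^{1/4}\rfloor$ and $O=\mathbb E_{x,r}W_x$. On the range of $P_{x,R}$, the digits in the ball of radius $r$ lie in $[-M,M]$. Hence $\|(\widehat W_x-\widehat O)P_{x,R}\|=O(R^{-\infty})$. Theorem 4.4, applied to $O^2$, gives
$$\|\widehat OP_{x,R}\|^2\le\|OP\|^2+Ce^{Cr^3-cR}=O(R^{-\infty}).$$
Therefore $\|\widehat W_xP_{x,R}\|=O(R^{-\infty})$.

Now resolve the identity into the orthogonal projections
$$E_0=1-P_{x,0},\qquad E_R=P_{x,R-1}-P_{x,R}\quad(1\le R\le L),\qquad E_{L+1}=P .$$
We have shown that $\|\widehat W_xE_R\|\le\epsilon_R^2$ for a bounded sequence $\epsilon_R=O(R^{-\infty})$. By self-adjointness, $\|E_R\widehat W_xE_{R'}\|\le\epsilon_R\epsilon_{R'}$. The Cauchy–Schwarz inequality gives
$$|\langle\psi,\widehat W_x\psi\rangle|\le\Big(\sum_R\epsilon_R\|E_R\psi\|\Big)^2\le C\sum_R\epsilon_R\|E_R\psi\|^2 .$$
For $R\le L$ we have $E_R\le\kappa^{-1}\widehat H_{x,R}$ by (4.1), and $\sum_x\widehat H_{x,R}\le C(R+1)^3\widehat H$. The term $R=L+1$ contributes $O(L^{-\infty})$. Sum over $x$ and compress to the finite spins. ∎

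We use two standard consequences of Lieb–Robinson bounds [BMNS12, NSY19]. In both, the resulting bounds depend only on the bounds of the inputs, and not on the site dimensions.

- **(Q1)** Let $H'$ be the sum of an exponentially local self-adjoint family, and let $(V_x)$ be exponentially local. If $w$ is bounded and $w(t)=O(|t|^{-\infty})$, then the operators $\int w(t)\,e^{\mathrm itH'}V_xe^{-\mathrm itH'}dt$ form an almost local family.
- **(Q2)** Evolution for time at most one under a time-dependent sum of an almost local self-adjoint family is locality preserving. Locality preserving unitaries are closed under products, and they conjugate almost local families to almost local families.

Say that $H'$ is *$\varepsilon$-close* to $H$ if there are a locality preserving $U$ and a real number $E$ such that $U^*H'U$ commutes with $P$ and
$$\pm(U^*H'U-H-E)\le\varepsilon H+O(L^{-\infty}).$$
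Suppose $\varepsilon\le\frac13$ and $L$ is large. Then $UPU^*$ is the spectral projection of $H'$ for its lowest $|G|^2$ eigenvalues. These agree up to $O(L^{-\infty})$, and the gap above them is at least $\kappa/2$.

**Proposition 5.2.** *Let $H'$ and $V=\sum_xV_x$ be sums of exponentially local self-adjoint families, and let $H'$ be $\varepsilon$-close to $H$. There is a constant $C$, depending only on $K$ and the locality bounds of $H'$, $V$ and $U$, with the following property. If $0\le s\le1$ and $\varepsilon+Cs\le\frac13$, then $H'+sV$ is $(\varepsilon+Cs)$-close to $H$.*

*Proof.* Choose a real even Schwartz function $w$ with $\int w=1$ and with Fourier transform supported in $[-\kappa/4,\kappa/4]$. Put $H_s=H'+sV$ and $\tau^s_t(O)=e^{\mathrm itH_s}Oe^{-\mathrm itH_s}$. Define
$$\mathcal F_s(O)=\int w(t)\,\tau^s_t(O)\,dt,\qquad \mathcal I_s(O)=\int w(t)\int_0^t\tau^s_{t'}(O)\,dt'\,dt .$$
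Then $\mathrm i[H_s,\mathcal I_s(O)]=\mathcal F_s(O)-O$. Solve $\frac{d}{ds}U_s=\mathrm i\,\mathcal I_s(V)U_s$ with $U_0=U$. By (Q1) and (Q2), $U_s$ is locality preserving. Moreover,
$$\frac d{ds}\,U_s^*H_sU_s=U_s^*\mathcal F_s(V)U_s. \tag{5.1}$$

Suppose that the gap above the lowest $|G|^2$ eigenvalues of $H_t$ is at least $\kappa/3$ for $0\le t\le s$. Let $P_t$ be the corresponding spectral projection. Each $\mathcal F_t(V_x)$ commutes with $P_t$, by the choice of $w$. By (5.1) and first-order perturbation theory, $U_t^*P_tU_t$ is constant, so it equals $P$. Thus
$$U_s^*H_sU_s=U^*H'U+s\sum_xW_x,\qquad W_x=\frac1s\int_0^sU_t^*\mathcal F_t(V_x)U_t\,dt .$$
The family $(W_x)$ is almost local and commutes with $P$. By Lemma 5.1, $H_s$ is $(\varepsilon+Cs)$-close to $H$.

If $\varepsilon+Cs\le\frac13$, the gap of $H_s$ is then at least $\kappa/2$. By continuity of eigenvalues, it cannot fall to $\kappa/3$ in the stated range of $s$. ∎

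**Theorem 5.3.** *Fix $r$ sufficiently large. For every sum $V$ of an exponentially local self-adjoint family, there is an $s_0>0$ with the following property. For $|s|\le s_0$ and large $L$, the Hamiltonian $H^{(r)}+sV$ satisfies:*

1. *Its lowest $|G|^2$ eigenvalues agree up to $O(L^{-\infty})$, and the gap above them is at least $\kappa/2$.*
2. *Their spectral projection is $UPU^*$, with $U$ locality preserving.*
3. *The compression by $UPU^*$ of any $O$ supported in a ball of radius $L^{1/4}$ is a scalar up to $\|O\|\,O(L^{-\infty})$.*
4. *The string operators $U\bar X_jU^*$ and $U\bar Z_jU^*$ are unitary on this spectral subspace and satisfy (4.3) there.*

*Proof.* By (3.3) and Proposition 5.2 with $H'=H$, the Hamiltonian $H^{(r)}$ is $\frac16$-close to $H$ once $r$ is large. Apply the proposition again with $H'=H^{(r)}$ and the perturbations $\pm V$. This gives (1) and (2). For (3), approximate $U^*OU$ in a ball of radius $2L^{1/4}$, and use Theorem 4.4 with $R=L$. Statement (4) follows from Proposition 4.2. ∎

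### 5.2 The obstruction

**Definition 5.4.** A projection is *$r_0$-layered* if it is a product of commuting projections, each supported in at most $r_0$ consecutive layers. No locality within the layers is required.

The ground state projection of a finite-range commuting projector Hamiltonian is layered. For the planar models of [LZ26], commutation of the projections for neighbouring strips was verified by direct computation. It holds for a general reason.

**Lemma 5.5.** *The ground state projection of a frustration-free interaction that is reflection positive across all planes between layers is $2$-layered.*

*Proof.* A term that meets both sides of such a plane is symmetric about it, so it lies in two adjacent layers. Let $h_j$ be the sum of the terms joining layers $j$ and $j+1$, plus half of the terms inside each of these layers. Then $h_j$ has the form (3.4). Let $Q_j$ be its ground state projection. By frustration-freeness, the full ground state projection is $P'=\bigwedge_jQ_j$.

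We use the following result of [LZ25, Propositions 3.13, 3.17 and Theorem 3.18]. Let $Q$ be the ground state projection of an operator of the form (3.4) on $\mathcal H_-\otimes\mathcal H_+$. Identify vectors with operators on $\mathcal H_+$ through the reflection. Then there are a $*$-algebra $\mathcal A\subset\mathcal B(\mathcal H_+)$ and an element $\Xi$, invertible in $\mathcal A$, with two properties. First, $Q\in\mathcal B(\mathcal H_-)\otimes\mathcal A$. Second, every vector in the range of $Q$ is $W\Xi$ for some $W$ that commutes with $\mathcal A$.

For $Y\in\mathcal A$ we have $YW\Xi=W\Xi\,(\Xi^{-1}Y\Xi)$. So $Y$ acts on the range of $Q$ as an operator on $\mathcal H_-$. By symmetry, the same holds with the two sides exchanged. Thus
$$Q_j\in\mathcal A_j^\uparrow\otimes\mathcal A^\downarrow_{j+1},$$
where these are $*$-algebras on layers $j$ and $j+1$, and each element of one acts on the range of $Q_j$ as an operator on the other layer.

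Let $N_j$ be the support projection of the partial trace of $P'$ onto layer $j$. An operator $O$ on that layer satisfies $OP'=0$ if and only if $ON_j=0$. Take $Y\in\mathcal A^\uparrow_j$ and $W\in\mathcal A_j^\downarrow$. Then $YP'=Y'P'$ and $WP'=W'P'$, with $Y'$ on layer $j+1$ and $W'$ on layer $j-1$.

It follows that $(1-N_j)YP'=Y'(1-N_j)P'=0$. Since $\mathcal A^\uparrow_j$ is a $*$-algebra, it commutes with $N_j$, and so does $\mathcal A_j^\downarrow$. Furthermore,
$$YWP'=W'Y'P'=Y'W'P'=WYP',$$
so $[Y,W]N_j=0$. Hence the projections $Q_jN_jN_{j+1}$ commute. Each lies between $P'$ and $Q_j$, so their product is $P'$. ∎

**Theorem 5.6.** *Fix $r_0$ and a locality bound as in Definition 3.1, and let $L$ be large. Add any finite auxiliary spins to the sites, and let $P_{\mathrm{aux}}$ be any nonzero projection on them. Then there is no unitary $U$ with the given locality bound such that $U(P\otimes P_{\mathrm{aux}})U^*$ is $r_0$-layered.*

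*Proof.* Put $\tilde P=P\otimes P_{\mathrm{aux}}$, and suppose that $P'=U\tilde PU^*=\prod_kQ_k$ is $r_0$-layered. Here $\approx$ means equality up to an error that tends to zero as $L\to\infty$, uniformly in all the data.

Choose $j$ as in Lemma 3.2(3), and put $Z=\bar Z_0$ and $X=\bar X_j$. On the range of $\tilde P$ these are unitaries, and
$$ZXZ^*X^*=e^{2\pi\mathrm i\Gamma_j},\qquad 0<|\Gamma_j|\le Ce^{-cL}. \tag{5.2}$$
We will join $1$ to $Z$ by a path of unitaries that almost commute with $X$.

By Proposition 4.2, $UZU^*\approx O$ for some $O$ supported in the slab $|x_3|\le L/10$. Let $Q$ be the product of those $Q_k$ whose layers meet this slab. Then $QOQ$ commutes with every $Q_k$, and
$$QOQ\,P'=P'OP'\approx UZ\tilde PU^* .$$

Let $\mathcal B$ be the algebra of operators that are supported in $|x_3|\le L/10+r_0$ and commute with $P'$. It is a finite-dimensional unital $C^*$-algebra containing $QOQ$. So there is a polar decomposition
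$$QOQ=e^{\mathrm ih}|QOQ|,\qquad h=h^*\in\mathcal B .$$
On the range of $P'$, the operator $QOQ$ is approximately unitary. Hence $e^{\mathrm ih}P'\approx UZ\tilde PU^*$.

The unitaries $Y_t=U^*e^{\mathrm ith}U$, $0\le t\le1$, commute with $\tilde P$. They are approximately supported in $|x_3|\le L/5$, uniformly in $t$. The operator $X$ is approximately supported in $|x_3-L/2|\le L/5$. Therefore $[Y_t,X]\approx0$.

Restrict everything to the range of $\tilde P$. There $Y_0=1$ and $Y_1\approx Z$, so we may extend the path by a short arc that ends at $Z$. Along the whole path, $Y_tXY_t^*X^*\approx1$. With the principal logarithm, define
$$\operatorname{wind}(t)=\frac1{2\pi\mathrm i}\operatorname{Tr}\log\big(Y_tXY_t^*X^*\big).$$
This function is continuous. It is integer-valued, because a commutator has determinant one. It equals $0$ at the start of the path. By (5.2), it equals $\Gamma_j\operatorname{rank}\tilde P\neq0$ at the end. This is a contradiction. ∎

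Theorem 2 follows from Theorem 5.6, Lemma 5.5 and Theorem 5.3(2). Indeed, the unitary in Theorem 5.3 remains locality preserving when auxiliary spins are added, by (Q2). Ancillas in a product state also leave a layered projection layered.

## 6 Examples

### 6.1 Quadratic irrationals

Let $K=k-z-z^{-1}$ with $k\ge3$, and put $\lambda=\frac{k+\sqrt{k^2-4}}2$. Then
$$\Gamma^\infty_j=\frac{\lambda^{-|j|}}{\sqrt{k^2-4}},\qquad |G|=\lambda^L+\lambda^{-L}-2 .$$
The braiding phase within a layer converges to $\exp(2\pi\mathrm i/\sqrt{k^2-4})$. Since $k^2-4$ is not a square, this is not a root of unity. So no fixed nonzero multiple of the basic excitation braids trivially on large tori. Different values of $k$ give different degeneracies, and hence different phases.

The case $k=3$ is the model of Section 2. It has $\lambda=\phi^2$ and four spins of dimension nine at each site. Its frustration-free Hamiltonian has gap at least $4\sin^2(\pi/10)=\phi^{-2}$.

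### 6.2 Stacks of toric codes

The formulas of Section 3 also make sense for a constant $K=k\ge2$. Then $u_j=n_j/k$ and $G=(\mathbb Z/k)^L$. The ground space is that of a stack of $\mathbb Z/k$ toric codes, embedded by on-site isometries, so it is a commuting projector code. Here Lemma 3.2(3) fails, because $\Gamma_j=0$ for $j\ne0$.

Within the whole family, the phase therefore has a commuting projector model if and only if $K$ is constant.
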